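# Every non-fibered positive knot is Legendrian non-simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chekanov showed that the positive knot $5_2$ has two Legendrian representatives with equal classical invariants that are not Legendrian isotopic. We prove the same for every non-fibered positive knot. This determines which positive alternating knots are Legendrian simple. We also bound the numbers of Legendrian and transverse representatives from below in terms of the leading coefficient of the Alexander polynomial. The bounds are exact for positive twist knots, and they grow exponentially with the crossing number in a family of hyperbolic knots.

## 1. Introduction

All Legendrian and transverse knots are oriented and lie in the standard contact $\mathbb R^3\subset S^3$. A knot type is *Legendrian simple* if its Legendrian representatives are determined up to Legendrian isotopy by the Thurston–Bennequin number $tb$ and the rotation number $\operatorname{rot}$.

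### Previous results

Chekanov [C, Theorem 1.1] proved that the positive knot $5_2$ has two non-isotopic representatives with $(tb,\operatorname{rot})=(1,0)$. Eliashberg and Hofer independently found a similar example. Later work treats particular families.

- The positive twist knot with $2n+1$ crossings has exactly $\lceil n^2/2\rceil$ Legendrian representatives of maximal $tb$, and exactly $\lceil n/2\rceil$ transverse representatives of maximal self-linking number $sl$. This is due to Etnyre, Ng and Vértesi [ENV], building on [EFM, OSt].
- Ozsváth and Stipsicz [OSt] and Földvári [F] proved non-simplicity for two-bridge knots whose continued fractions satisfy certain conditions. Their lower bounds are linear in the length of one twist region.
- Földvári and Vértesi [FV] gave upper bounds for the double twist knots $K(4,m)$.
- Other non-simple families come from connected sums [EH2], cables [EH3, ELT] and twisting operations [W].

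Any two given Legendrian knots can be compared by an algorithm [DS, DP]. I know of no earlier non-simplicity theorem for a class as broad as the one below, and of no lower bound exponential in the crossing number for hyperbolic knots.

### New results

A knot is *positive* if it has a diagram with only positive crossings. Let $K$ be a nontrivial positive knot of genus $g$. Let $a$ be the absolute value of the leading coefficient of its Alexander polynomial. Then $K$ is fibered if and only if $a=1$ [Cr]. The maximal value of $tb$ is $2g-1$ [T].

**Theorem A.** *Every non-fibered positive knot has two Legendrian representatives with $(tb,\operatorname{rot})=(2g-1,0)$ that are not Legendrian isotopic, even as unoriented knots.*

Chekanov's knot is the smallest case.

Let $\operatorname{Sym}(K)$ be the group of isotopy classes of diffeomorphisms of $(S^3,K)$ that preserve the orientations of both $S^3$ and $K$. It is finite when $K$ is hyperbolic.

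**Theorem B.** *Let $K$ be a nontrivial positive knot with $s=|\operatorname{Sym}(K)|<\infty$. Consider its Legendrian representatives with $(tb,\operatorname{rot})=(2g-1,0)$.*

1. *At least $a/s$ of them have pairwise non-isotopic positive transverse push-offs. In particular, $K$ is transversely non-simple if $a>s$.*
2. *They form at least $(3a-2)/s$ Legendrian isotopy classes.*
3. *If $K$ is a two-bridge knot, they form at least $a^2/s$ Legendrian isotopy classes.*

**Corollary C.** *A nontrivial positive alternating knot is Legendrian simple if and only if it is a connected sum of one or more torus knots $T(2,2k+1)$.*

Two-bridge knots have $s\le4$, and hyperbolic positive twist knots have $s=2$ (see [S]). This gives the following consequences.

- The positive twist knot with $2n+1\ge5$ crossings has $a=n$. So parts 1 and 3 give exactly the numbers $\lceil n/2\rceil$ and $\lceil n^2/2\rceil$ of [ENV], and both parts are sharp.
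- A linear plumbing of $2g$ unknotted annuli with framing $-2$ bounds a hyperbolic positive two-bridge knot with $6g+1$ crossings and $a=4^g$. It has at least $16^g/4$ Legendrian representatives with equal classical invariants, and at least $4^g/4$ transverse ones.
- For even $m\le-4$, the knot $K(4,m)$ of [FV] is positive with $a=|m|$. So the quadratic upper bound in [FV] has the correct order for these knots.

### Method

Section 2 shows that, for a transverse knot with $sl=2g-1$, rotation numbers of curves on a minimal genus Seifert surface are invariants. The proof combines the exact triangle argument that Ozsváth and Stipsicz used for twist knots [OSt] with a theorem of Plamenevskaya [P].

Sections 3 and 4 construct many representatives and compute these invariants. As in [T, HS], each Seifert circle receives two cusps, and here we vary their positions. The count uses Kálmán's hypertrees [K]. Kálmán and Mathews [KM] used hypertrees to count tight contact structures on the complement of a fixed Seifert surface. Their count does not by itself distinguish knots, because an isotopy of knots need not preserve the surface.

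The idea of comparing the two transverse push-offs of one Legendrian knot appears in [OST].

## 2. Rigidity of rotation numbers

Let $T$ be a transverse knot with Seifert surface $\Sigma$. Let $\gamma$ be an oriented non-separating simple closed curve in the interior of $\Sigma$, and let $\lambda\in\mathbb Z$ be the framing of $\gamma$ induced by $\Sigma$. A *realization* of $\gamma$ is an oriented Legendrian knot in $S^3\setminus T$ that has $tb=\lambda$ and is smoothly isotopic to $\gamma$ in $S^3\setminus T$.

**Theorem 2.1.** *If $sl(T)=-\chi(\Sigma)$, then any two realizations of $\gamma$ have the same rotation number.*

We use four facts about Heegaard Floer homology over $\mathbb Z/2$ and the contact class $c(\xi)\in\widehat{HF}(-Y,\mathfrak s_\xi)$.

**(H1)** Let $W$ be the cobordism from $(Y,\xi)$ to $(Y',\xi')$ given by a Legendrian surgery. The induced map $F_W:\widehat{HF}(-Y')\to\widehat{HF}(-Y)$ depends only on the smooth cobordism, and it sends $c(\xi')$ to $c(\xi)$. See [OS2, OS3, LS], and [HT] for naturality.

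**(H2)** Let $Y'$ and $Y''$ be obtained by surgery on a knot in $Y$ with framings $\lambda-1$ and $\lambda$. The maps induced by the two-handle cobordisms form an exact sequence [OS1, OS3]
$$\widehat{HF}(-Y'')\to\widehat{HF}(-Y')\to\widehat{HF}(-Y).$$

**(H3)** Let $Z\subset Y$ be a closed connected oriented surface of positive genus. If $\widehat{HF}(Y,\mathfrak s)\ne0$, then $|\langle c_1(\mathfrak s),[Z]\rangle|\le2g(Z)-2$ [OS1, Theorem 7.1].

**(H4)** If two Stein structures on a compact four-manifold have non-isomorphic $\mathrm{Spin}^c$ structures, then the induced contact structures on the boundary have different contact classes [P].

*Proof of Theorem 2.1.* Let $\gamma_1,\gamma_2$ be realizations, and fix smooth isotopies from them to $\gamma$ in $S^3\setminus T$. Choose a tubular neighborhood $U$ of $T$ that misses both isotopies and meets $\Sigma$ in a collar.

*Step 1: a Legendrian knot with $tb=1$.* Take a Legendrian approximation of $T$ in $U$. It satisfies $tb-\operatorname{rot}=2g(\Sigma)-1$.

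Connected sum with a small Legendrian trefoil with $(tb,\operatorname{rot})=(1,0)$ raises $tb$ by two and the genus of the surface by one. Do this inside $U$ until $tb\ge1$ and the genus is at least two. Then stabilize negatively until $tb=1$, which preserves $tb-\operatorname{rot}$.

We obtain a Legendrian knot $\Lambda\subset U$ bounding a surface of genus $k\ge2$ that agrees with $\Sigma$ outside $U$. It satisfies
$$tb(\Lambda)=1,\qquad\operatorname{rot}(\Lambda)=2-2k.$$

*Step 2: two Stein structures.* Attach a Stein handle to $B^4$ along $\Lambda$. Call the result $X$, with contact boundary $(Y,\xi)$. The smooth framing is zero, so the surface caps off to a closed surface $Z\subset Y$ of genus $k$ that contains $\gamma$. On the class of a Stein two-handle, $c_1$ equals the rotation number of the attaching circle [G]. Hence $|\langle c_1(X),[Z]\rangle|=2k-2$.

Let $W$ be the trace of $(\lambda-1)$-surgery on $\gamma\subset Y$, and let $Y'$ be its other end. The chosen isotopy identifies the Legendrian surgery cobordism of $\gamma_i$ with $W$, by a diffeomorphism that is the identity on $Y$. So $X\cup W$ has Stein structures $J_1,J_2$, which induce contact structures $\xi_1,\xi_2$ on $Y'$.

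The isotopies miss $U$, so both identifications take the class of the new handle to the same class $S\in H_2(X\cup W)$. Thus
$$\langle c_1(J_i),S\rangle=\operatorname{rot}(\gamma_i).\tag{1}$$

*Step 3: the contact classes agree.* Let $Y''$ be the $\lambda$-surgery on $\gamma\subset Y$. Let $Z_0$ be a parallel copy of $Z$ disjoint from the surgery region. It lies in each of $Y,Y',Y''$, and these copies are homologous in the cobordisms of (H2). So the maps in (H2) respect the splitting of the groups by the value of $|\langle c_1(\mathfrak s),[Z_0]\rangle|$.

In $Y''$, the copy of $\gamma$ on $Z_0$ bounds a compressing disk, because $\lambda$ is the surface framing. Since $\gamma$ is non-separating, compression gives a connected surface of genus $k-1\ge1$. By (H3), the summand of $\widehat{HF}(-Y'')$ with value $2k-2$ vanishes. Hence $F_W$ is injective on the summand of $\widehat{HF}(-Y')$ with value $2k-2$.

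Both $c(\xi_1)$ and $c(\xi_2)$ lie in this summand, and both map to $c(\xi)$ by (H1). So they are equal. By (H4), $c_1(J_1)=c_1(J_2)$, and (1) completes the proof. ∎

## 3. Cut systems

We measure plane angles **clockwise**. The direction with angle $\psi$ is $v(\psi)=(\cos\psi,-\sin\psi)$.

Fix a positive diagram $D$ of $K$. Draw its Seifert circles as disjoint smooth curves. Represent each crossing by a short straight *rung*, which is perpendicular to two parallel, equally directed straight segments of Seifert circles. The diagram is recovered by replacing these segments with two strands that cross at a small angle.

The ends of the rungs divide the circles into oriented *edges*. These are the edges of the four-valent graph $D$, whose vertices are the crossings. A *face* is a component of the complement of the circles and rungs. The boundary of a face $f$ runs along an even number $2k_f$ of rungs, because its direction relative to the Seifert circles reverses at each rung.

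Put $\varepsilon(C)=1$ if the circle $C$ is clockwise, and $\varepsilon(C)=-1$ otherwise.

An *angle function* assigns to each crossing $p$ a real number $t(p)$ such that the two segments at $p$ have direction $v(t(p))$. For an edge $e$ from $p$ to $q$ with total turning $\tau(e)$, define an integer $m(e)$ by
$$\tau(e)-2\pi m(e)=t(q)-t(p).\tag{2}$$
The sum of $m$ over a circle $C$ is $\varepsilon(C)$. Replacing $t$ by $t+2\pi u$, with $u$ integer valued, replaces $m$ by $m-du$, where $du(e)=u(q)-u(p)$.

**Definition.** A cochain $m$ arising from (2) is a *cut system* if it is nonzero on exactly one edge of each Seifert circle. These are the *cut edges*. Let
$$h(m)\in H^1(D;\mathbb Z)$$
be the class of the cochain $|m|$, which is $1$ on the cut edges and $0$ elsewhere.

Two cut systems $m,m'$ are *adjacent* if $m'=m-du$ for some $u$ with values in $\{0,1\}$. This relation is reflexive and symmetric. Put
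$$H=\{h(m):m\text{ is a cut system}\},\qquad P=\{(h(m),h(m')):m,m'\text{ are adjacent}\}.$$

**Lemma 3.1.** *Choose one edge on each Seifert circle. Let $i_f$ count the chosen edges on $\partial f$ whose circles enclose $f$, and let $o_f$ count the other chosen edges on $\partial f$. The chosen edges are the cut edges of a cut system if and only if*
$$o_f-i_f=k_f-1\quad\text{for every bounded face }f.\tag{3}$$

*Proof.* Traverse $\partial f$ clockwise. The total turning is $2\pi$, and each rung contributes $\pi$. So every cochain from (2) takes the value $1-k_f$ on $\partial f$. These boundaries generate $H_1(D)$, so this property characterizes the integer cochains that arise from (2).

Consider the cochain equal to $\varepsilon(C)$ on the chosen edge of each circle $C$ and zero elsewhere. It takes the value $i_f-o_f$ on $\partial f$. ∎

**Lemma 3.2.** $|H|\ge a$.

*Proof.* A *region* is a component of the complement of the Seifert circles. For a region $R$ containing rungs, let $G_R$ be the graph in the sphere whose vertices are the circles bounding $R$ and whose edges are the rungs in $R$. It is connected, since $D$ is. It is bipartite, with classes $A$ and $B$ determined by the side of the oriented circle on which $R$ lies.

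The faces of $G_R$ form the set $\mathcal F$ of faces in $R$. Each $f\in\mathcal F$ has $k_f$ corners at vertices of $A$ and $k_f$ corners at vertices of $B$.

Let $Q_R$ be the plane bipartite graph on $A\cup\mathcal F$ with one edge for each corner at a vertex of $A$. Each face of $Q_R$ contains exactly one vertex of $B$. A *hypertree* is a vector $(\deg_{\mathcal T}f-1)_{f\in\mathcal F}$, where $\mathcal T$ is a spanning tree of $Q_R$.

The number $\rho_R$ of hypertrees does not depend on which class is called $A$. It equals the absolute value of the leading Alexander coefficient of the special alternating link with Seifert graph $G_R$. This is proved in [K, MS]; see [KM, §1.1].

The surface given by Seifert's algorithm on $D$ is a Murasugi sum of the corresponding surfaces of these links. Its Seifert matrix is block triangular with nonsingular diagonal blocks, so $a=\prod_R\rho_R$ (see [Cr]).

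Fix a hypertree, and a spanning tree $\mathcal T$ inducing it, for each $R$. We choose cut edges region by region, from the outside inward. When we reach a bounded region, its outer circle already has a cut edge, and we choose cut edges on its other boundary circles.

A bounded region without rungs is a disk, and there (3) reads $0-1=0-1$. If the unbounded region has no rungs, cut its single boundary circle anywhere.

Now suppose $R$ contains rungs. Choose a face $f_0$ and a vertex $A_0\in A$ as follows.

- If $R$ is bounded, name the classes so that its outer circle $A_0$ lies in $A$. Let $f_0\in\mathcal F$ be the face next to the cut edge of $A_0$.
- If $R$ is unbounded, let $f_0$ be the unbounded face. Choose $A_0\in A$ on $\partial f_0$ and cut it at an edge on $\partial f_0$.

In both cases, choose $B_0\in B$ on $\partial f_0$ and cut it at an edge on $\partial f_0$.

Root $\mathcal T$ at $A_0$. Cut every other circle of $A$ at an edge on the boundary of its parent face. This puts $\deg_{\mathcal T}f-1$ cuts on $\partial f$.

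The edges of $Q_R$ outside $\mathcal T$ are dual to a spanning tree $\mathcal T^*$ on $B$. Each edge of $\mathcal T^*$ runs inside one face $f$, and $f$ contains $k_f-\deg_{\mathcal T}f$ of them. Root $\mathcal T^*$ at $B_0$. Cut every other circle of $B$ at an edge on the boundary of the face that contains its parent edge.

Apart from the cuts of $A_0$ and $B_0$, each face $f$ receives $k_f-1$ cuts. If $R$ is bounded, those two cuts contribute $-1$ and $+1$ to $o_{f_0}-i_{f_0}$. If $R$ is unbounded, there is no condition at $f_0$. So (3) holds, and we obtain a cut system $m$.

Along $\partial f$, the circles of $A$ and of $B$ run in opposite directions. Hence, for each bounded $f\in\mathcal F$,
$$\langle h(m),\partial f\rangle=\pm\bigl(k_f+1-2\deg_{\mathcal T}f\bigr),$$
with a sign independent of the chosen trees. The degree of the unbounded face is determined by the other degrees. So $h(m)$ determines all the chosen hypertrees, and $|H|\ge\prod_R\rho_R=a$. ∎

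**Lemma 3.3.** *We have $|P|\ge3a-2$. If $a\ge2$, there are adjacent cut systems with $h(m)\ne h(m')$.*

*Proof.* Any two cut systems can be written as $m$ and $m-du$ with $u\ge0$. On each circle, either their cut edges coincide and $u$ is constant, or $u$ takes exactly two consecutive values.

So for each integer $j\ge0$ and each circle, $\min(u,j)$ is either constant on that circle or equal to $u$ on it. Therefore $m_j=m-d\min(u,j)$ is a cut system. Consecutive $m_j$ are adjacent, $m_0=m$, and $m_j=m-du$ for large $j$.

Thus $P$ is a reflexive symmetric relation whose graph on $H$ is connected. It follows that $|P|\ge|H|+2(|H|-1)$. Both claims now follow from Lemma 3.2. ∎

**Lemma 3.4.** *If $K$ is a two-bridge knot, then $D$ can be chosen so that $|P|\ge a^2$.*

*Proof.* Take the standard reduced alternating four-plat diagram. It is positive by [N]. A positive alternating diagram is special, so its Seifert graph is one of its two checkerboard graphs. For a four-plat, this graph is a fan: a path, together with a hub joined by spokes to some vertices of the path, including both ends. Multiple spokes are allowed.

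Draw the path horizontally with the hub above it. Each vertex is then a Seifert circle, and each corner is an edge of $D$. The graph is bipartite, so the path reads
$$B_0,A_1,B_1,\dots,A_n,B_n$$
from left to right, and all spokes end at vertices $B_j$. Let $f(j)$ be the bounded face above $A_j$. Each bounded face $f$ equals $f(j)$ for exactly $k_f-1$ values of $j$.

For each $j$, make two independent choices:

- for $m$, cut either $B_{j-1}$ or $A_j$ at its corner in $f(j)$;
- for $m'$, cut either $A_j$ or $B_j$ at its corner in $f(j)$.

In each system, cut all remaining circles at their corners in the unbounded face. Both are cut systems by (3).

Set $u=1$ on the crossing $B_{j-1}A_j$ if $m$ chose $B_{j-1}$. Set $u=1$ on the crossing $A_jB_j$ if $m'$ chose $B_j$. Set $u=0$ on all other crossings. We claim that, going clockwise around any vertex, the jump of $u$ across a corner $e$ is $|m|(e)-|m'|(e)$.

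At the upper corner $e$ of $A_j$, the jump is $(1-|m'|(e))-(1-|m|(e))$, as claimed. Passing over the top of $B_j$, the function $u$ drops by one at an $m'$-cut and rises by one at an $m$-cut, as claimed. At the hub, both sides vanish. The claim at the remaining corners follows because both sides sum to zero around each vertex. Hence $m'=m-du$, and the two systems are adjacent.

Let $x_f$ be the number of vertices $A_j$ that $m$ cuts in $f$. Then $\langle h(m),\partial f\rangle=\pm(k_f-1-2x_f)$. The numbers $x_f$, and their analogues for $m'$, range independently over $\{0,\dots,k_f-1\}$. So $|P|\ge\prod_fk_f^2$, where $f$ ranges over the bounded faces.

Finally, the Seifert surface is a linear plumbing of unknotted annuli with framings $-k_f$, so $a=\prod_fk_f$. ∎

## 4. The representatives

### 4.1. The model and markings

On $\mathbb R^3$ we use the contact form
$$\alpha=\sin z\,dx+\cos z\,dy.$$
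It is the standard form $dw-p\,dq$ in the global coordinates $w=x\sin z+y\cos z$, $p=x\cos z-y\sin z$, $q=z$. We have $\alpha\wedge d\alpha=dx\wedge dy\wedge dz$. Diagrams are projections to the $(x,y)$-plane, with larger $z$ on top.

The contact planes have the oriented frame $(\partial_z,V)$, where $V=(v(z),0)$. Their unit normal is $N=(\sin z,\cos z,0)$.

A horizontal vector $v(\psi)$ at height $z$ satisfies $\alpha(v(\psi))=\sin(z-\psi)$. So a plane curve with continuous tangent angle $\psi$ has a Legendrian lift $z=\psi$. Any lift with $z-\psi\in(0,\pi)$ is positively transverse. We call $z=\psi+\pi/2$ the *normal lift*. A planar isotopy of a generic immersed curve induces a transverse isotopy of its normal lift.

Fix a knot $K$ with diagram $D$. A *marking* of a knot $K'$ is an isotopy class of diffeomorphisms $(S^3,K)\to(S^3,K')$ preserving both orientations. A knot of this type has exactly $|\operatorname{Sym}(K)|$ markings. Isotopies carry markings along.

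Call a knot *standard* if its diagram is identified with $D$ up to planar isotopy and up to small kinks and cusps inside edges. To mark a standard knot, remove the kinks and cusps, undo the planar isotopy, and interpolate heights linearly. Each removal takes place in a ball meeting the knot in an unknotted arc, so it involves no choice that affects the marking.

Isotopies through standard knots preserve these markings. All the representatives of $K$ constructed below are standard and are marked in this way.

### 4.2. The transverse knots

Let $m$ be a cut system with angle function $t$. In each cut edge $e$, insert a small kink that changes the turning by $-2\pi m(e)$. By (2), the resulting curve has a continuous real tangent angle $\psi$ that is close to $t(p)$ on both strands at each crossing $p$. Let $T(m)$ be its normal lift.

At a crossing of $D$, the upper strand has slightly larger clockwise angle, so the crossing is positive. At a kink, the upper angle exceeds the lower one by a number in $(\pi,2\pi)$, so the crossing is negative. Since $\partial_z$ is a nowhere zero section of the contact structure, $sl$ equals the writhe. Thus
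$$sl(T(m))=\#\{\text{crossings of }D\}-\#\{\text{Seifert circles}\}=2g-1.\tag{4}$$
The last equality holds because Bennequin's inequality forces the surface from Seifert's algorithm to have minimal genus.

Let $\Sigma$ be the following form of this surface. Hang a vertical wall down from each Seifert circle. Close the walls with disjoint horizontal disks far below. Add a twisted band at each crossing. This construction depends only on the diagram, so the markings identify the resulting surfaces for all standard knots.

Let $\gamma$ be an oriented simple cycle in the Seifert graph, whose vertices are the circles and whose edges are the rungs. It determines a simple closed curve on $\Sigma$ up to isotopy, which we also call $\gamma$. This curve is non-separating, because it is nonzero in $H_1(\Sigma)$ and $\partial\Sigma$ is connected.

Let $\widehat\gamma$ be the cycle in $D$ that follows each visited circle *forward*, from the crossing where $\gamma$ enters to the crossing where it leaves. The cycles $\widehat\gamma$ and the Seifert circles generate $H_1(D)$. Every $h(m)$ takes the value $1$ on every Seifert circle. Therefore
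$$\text{the numbers }\langle h(m),\widehat\gamma\rangle\text{ determine }h(m).\tag{5}$$

**Proposition 4.1.** *For each such $\gamma$ there is a constant $\kappa(\gamma)$ with the following property. For every cut system $m$, the curve $\gamma$ has a realization in the complement of $T(m)$ with rotation number*
$$\kappa(\gamma)+\langle h(m),\widehat\gamma\rangle.$$

*Proof.* We first describe $\Sigma$ near a crossing $p$. A rigid motion of the plane, combined with the matching shift in $z$, preserves $\alpha$, $V$ and $\partial_z$. So we may assume that $t(p)=0$, that the two straight segments are $\{y=\pm\delta,\ |x|\le\ell\}$, and that the rung lies in $\{x=0\}$.

Let the strands of $D$ be $y=\pm b(x)$. Here $b$ is odd, $b'>0$ on $(-\ell,\ell)$, and $b(x)=\delta$ for $x\ge\ell$. Put $\eta=\arctan b'$. The two strands of $T(m)$ consist of the points
$$\bigl(x,\,b(x),\,\tfrac\pi2-\eta(x)\bigr)\quad\text{and}\quad\bigl(-x,\,b(x),\,\tfrac\pi2+\eta(x)\bigr),\qquad|x|\le\ell.$$
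The band is the union of the straight segments joining these pairs of points. It meets the walls $\{y=\pm\delta,\ z\le\pi/2\}$ along their top edges, where we round the creases. Its core is the rung lifted to height $\pi/2$.

Let $\Gamma\subset\Sigma$ be the union of the following arcs:

- the lift $z=\psi$ of each Seifert circle, with a small interval at its kink removed;
- the vertical segment $\psi\le z\le\psi+\pi/2$ over each end of each rung;
- the core of each band.

These arcs are tangent to $V$, $\partial_z$ and $V$ respectively. So $\Gamma$ is a Legendrian graph in the interior of $\Sigma$.

There is a unique embedded cycle in $\Gamma$ that uses the bands of $\gamma$ in order. Round its right-angle corners in the standard Legendrian way, and call the result $\gamma_m$. It is isotopic to $\gamma$ in the complement of $T(m)$.

*The framing.* Let $n$ be the unit normal to $\Sigma$ that equals $(\sin\psi,\cos\psi,0)$ on the walls. On the first two kinds of arc,
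$$N\cdot n=\cos(z-\psi)\ge0.$$

In the local model, cross the band from $y=-\delta$ to $y=\delta$. Here $N=\partial_x$. At the first crease, $n$ turns from $\partial_y$ to $-\partial_z$. Along the core, it is a positive multiple of $(\eta(x),0,x)$, with $x$ running from $-\ell$ to $\ell$. At the second crease, it turns from $\partial_z$ to $\partial_y$. So $N\cdot n\ge0$ throughout.

The normal fields $N$ and $n$ are therefore never opposite, and this persists after a sufficiently small rounding. They define the same framing, so $\gamma_m$ is a realization.

*The rotation number.* We compute the winding of the tangent vector in the frame $(\partial_z,V)$.

Across a band, the tangent passes through $\partial_z,\pm V,-\partial_z$. This contributes $\pm\frac12$. The sign depends only on the direction in which the rung is crossed, and not on $m$.

Along a circle, the tangent passes through $-\partial_z,\pm V,\partial_z$. This contributes $-\frac12$ if the circle is followed forward, and $+\frac12$ if it is followed backward. It is followed backward exactly when the forward arc contains the cut edge. The number of circles for which this happens is $\langle h(m),\widehat\gamma\rangle$. ∎

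### 4.3. The Legendrian knots

Let $\sigma(x,y,z)=(x,y,z+\pi)$. Then $\sigma^*\alpha=-\alpha$. So $\sigma$ takes Legendrian knots to Legendrian knots, preserves $tb$, and negates $\operatorname{rot}$. It preserves diagrams, and hence the markings of standard knots.

Write $L_+$ and $L_-$ for the positively and negatively transverse push-offs of a Legendrian knot $L$, both oriented like $L$. Then $\sigma(L_-)=(\sigma L)_+$.

**Proposition 4.2.** *Let $m,m'$ be adjacent cut systems. There is a standard Legendrian knot $L=L(m,m')$ with $(tb,\operatorname{rot})=(2g-1,0)$ such that $L_+$ is transversely isotopic to $T(m)$ and $\sigma(L_-)$ is transversely isotopic to $T(m')$. Both isotopies preserve markings.*

*Proof.* Choose angle functions $t$ and $t'=t+2\pi u$ for $m$ and $m'$, with $u\in\{0,1\}$. If $m=m'$, take $u=0$. Put $\theta=t+\pi u$.

In each cut edge of $m$, insert a small thorn that ends in a semicubical cusp and points out of the Seifert circle. Do the same for $m'$, so that a common cut edge receives two thorns.

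A thorn on a circle $C$ changes the total turning of the unoriented tangent line by $-\pi\varepsilon(C)$. By (2), along an edge $e$ from $p$ to $q$ this line now turns by
$$\tau(e)-\pi m(e)-\pi m'(e)=\theta(q)-\theta(p).$$
So the angle of the tangent line lifts to a continuous real function $z$ that is close to $\theta(p)$ on both strands at each crossing $p$. Using $z$ as the height gives a Legendrian knot $L$. As before, all its crossings are positive, so $L$ is standard.

Write the velocity of $L$ as $\mu V+\dot z\,\partial_z$. The positive push-off is obtained by moving $L$ by $\epsilon(\mu\,\partial_z-\dot zV)$ for small $\epsilon>0$. Indeed, $\alpha$ takes the value $\epsilon(\mu^2+\dot z^2)+O(\epsilon^2)$ on the new velocity. The projection of $L_+$ has velocity
$$(\mu-\epsilon\ddot z)\,v(z)+\epsilon\dot z^2\,v(z-\pi/2).$$
Its tangent angle $\psi$ therefore lies in $[z-\pi,z]$. Away from the cusps, $\psi$ is close to $z$ where $\mu>0$ and close to $z-\pi$ where $\mu<0$.

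At a crossing $p$, the sign of $\mu$ is $(-1)^{u(p)}$. So $\psi$ is close to $\theta(p)-\pi u(p)=t(p)$ there.

Near a cusp, the projection of the push-off has the usual local form $(\pm r^2/2,\ \pm r^3/3-\epsilon r)$, with parameter $r$. Thus each thorn becomes either an embedded bump, which adds no turning, or a single kink, which adds turning $-2\pi\varepsilon(C)$.

The total turning along $e$ is $t(q)-t(p)=\tau(e)-2\pi m(e)$. Hence there is exactly one kink on each cut edge of $m$, and there are no others.

Now interpolate the height of $L_+$ linearly to $\psi+\pi/2$. This preserves transversality, and it also preserves every crossing. At a crossing of $D$, both heights give a positive crossing. At a kink, the two angles differ by more than $\pi$, which forces the order of the heights. A planar isotopy then takes this normal lift to $T(m)$. All the knots involved are standard.

Apply the same argument to $\sigma L$. Its height is $z+\pi$, and the sign of $\mu$ is reversed. So the tangent angle of its positive push-off at $p$ is close to
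$$\theta(p)+\pi-\pi(1-u(p))=t'(p).$$
This gives the isotopy from $\sigma(L_-)$ to $T(m')$.

Finally, the self-linking numbers of these two transverse knots are $tb(L)\mp\operatorname{rot}(L)$. Both equal $2g-1$ by (4). So $tb(L)=2g-1$ and $\operatorname{rot}(L)=0$. ∎

## 5. Proofs of the main results

Legendrian and transverse isotopies extend to ambient contact isotopies. They therefore carry realizations to realizations and preserve their rotation numbers.

Let $L$ be any Legendrian representative of $K$ with $(tb,\operatorname{rot})=(2g-1,0)$. Let $\gamma$ be an oriented non-separating simple closed curve on any genus $g$ Seifert surface of $L$. Carry the surface and the curve along the short isotopies from $L$ to $L_\pm$.

If $\gamma$ has a realization in the complement of $L_\pm$, let $r_\pm(\gamma)$ be its rotation number. These numbers are well defined by Theorem 2.1, applied to $L_+$ and to $L_-$ with its orientation reversed.

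For $L=L(m,m')$ and a simple cycle $\gamma$ in the Seifert graph, Propositions 4.1 and 4.2 give
$$r_+(\gamma)=\kappa(\gamma)+\langle h(m),\widehat\gamma\rangle,\qquad r_-(\gamma)=-\kappa(\gamma)-\langle h(m'),\widehat\gamma\rangle.\tag{6}$$

**Proof of Theorem A.** Call $L$ *balanced* if $r_+(\gamma)+r_-(\gamma)=0$ for every genus $g$ Seifert surface and every curve $\gamma$ on it for which both numbers are defined. This property does not refer to a marking, so it is invariant under Legendrian isotopy. It is also invariant under reversing the orientation of $L$, which exchanges the two push-offs.

For any cut system $m$, the knot $L=L(m,m)$ is balanced. By Proposition 4.2, the map $\sigma$ followed by a contact isotopy takes $L_-$ to $L_+$ and preserves markings. For any $\gamma$, it therefore takes a realization for $L_-$ to a realization of the same curve for $L_+$, and it negates the rotation number. Theorem 2.1 then gives $r_+(\gamma)=-r_-(\gamma)$.

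If $K$ is not fibered, then $a\ge2$. Lemma 3.3 gives adjacent cut systems with $h(m)\ne h(m')$. By (5) and (6), the knot $L(m,m')$ has
$$r_+(\gamma)+r_-(\gamma)=\langle h(m)-h(m'),\widehat\gamma\rangle\ne0$$
for some $\gamma$. So it is not balanced, and it is not Legendrian isotopic to $L(m,m)$ with either orientation. ∎

**Proof of Theorem B.** By Theorem 2.1, Proposition 4.1 and (5), the marked transverse isotopy class of $T(m)$ determines $h(m)$. So the positive push-offs of the knots $L(m,m)$ represent at least $|H|$ marked transverse classes.

By (5) and (6), the marked Legendrian isotopy class of $L(m,m')$ determines the pair $(h(m),h(m'))$. So these knots represent at least $|P|$ marked Legendrian classes.

A knot has $s$ markings, so each unmarked isotopy class gives rise to at most $s$ marked classes. Parts 1, 2 and 3 now follow from Lemmas 3.2, 3.3 and 3.4 respectively. ∎

The marked counts in this proof hold for every nontrivial positive knot, whether or not its symmetry group is finite.

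**Proof of Corollary C.** Suppose a positive alternating knot is Legendrian simple. By Theorem A, it is fibered. It has a special alternating diagram by [N]. A special alternating knot with monic Alexander polynomial is a connected sum of knots $T(2,2k+1)$ [M].

Conversely, every Legendrian positive torus knot is obtained by stabilizing the unique representative of maximal $tb$ [EH1]. Every Legendrian representative of a connected sum is a connected sum of representatives of the summands, and stabilizations can be moved between summands [EH2].

So all representatives of a connected sum of positive torus knots are stabilizations of one Legendrian knot. The invariants $tb$ and $\operatorname{rot}$ determine the numbers of positive and negative stabilizations, and hence the Legendrian isotopy class. ∎

## References

- [C] Yu. Chekanov, *Differential algebras of Legendrian links*, preprint (1997); published version, Invent. Math. 150 (2002).
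- [Cr] P. Cromwell, *Homogeneous links*, J. London Math. Soc. 39 (1989).
- [DP] I. Dynnikov, M. Prasolov, *An algorithm for comparing Legendrian knots*, arXiv:2309.05087.
- [DS] I. Dynnikov, V. Shastin, *Distinguishing Legendrian knots with trivial orientation-preserving symmetry group*, arXiv:1810.06460.
- [EFM] J. Epstein, D. Fuchs, M. Meyer, *Chekanov–Eliashberg invariants and transverse approximations of Legendrian knots*, Pacific J. Math. 201 (2001).
- [EH1] J. Etnyre, K. Honda, *Knots and contact geometry I*, J. Symplectic Geom. 1 (2001).
- [EH2] J. Etnyre, K. Honda, *On connected sums and Legendrian knots*, Adv. Math. 179 (2003).
- [EH3] J. Etnyre, K. Honda, *Cabling and transverse simplicity*, Ann. of Math. 162 (2005).
- [ELT] J. Etnyre, D. LaFountain, B. Tosun, *Legendrian and transverse cables of positive torus knots*, arXiv:1104.0550.
- [ENV] J. Etnyre, L. Ng, V. Vértesi, *Legendrian and transverse twist knots*, J. Eur. Math. Soc. 15 (2013).
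- [F] V. Földvári, *Legendrian non-simple two-bridge knots*, arXiv:1811.08841.
- [FV] V. Földvári, V. Vértesi, *Bounds on Legendrian double twist knots*, arXiv:2610.10747.
- [G] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).
- [HS] K. Hayden, J. Sabloff, *Positive knots and Lagrangian fillability*, Proc. Amer. Math. Soc. 143 (2015).
- [HT] M. Hedden, L. Tovstopyat-Nelip, *On naturality of the Ozsváth–Szabó contact invariant*, arXiv:2103.06396.
- [K] T. Kálmán, *A version of Tutte's polynomial for hypergraphs*, Adv. Math. 244 (2013).
- [KM] T. Kálmán, D. Mathews, *Tight contact structures on Seifert surface complements*, arXiv:1709.10304.
- [LS] P. Lisca, A. Stipsicz, *Ozsváth–Szabó invariants and tight contact three-manifolds, I*, Geom. Topol. 8 (2004).
- [M] K. Murasugi, *On a certain subgroup of the group of an alternating link*, Amer. J. Math. 85 (1963).
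- [MS] K. Murasugi, A. Stoimenow, *The Alexander polynomial of planar even valence graphs*, Adv. Appl. Math. 31 (2003).
- [N] T. Nakamura, *Positive alternating links are positively alternating*, J. Knot Theory Ramifications 9 (2000).
- [OSt] P. Ozsváth, A. Stipsicz, *Contact surgeries and the transverse invariant in knot Floer homology*, J. Inst. Math. Jussieu 9 (2010).
- [OS1] P. Ozsváth, Z. Szabó, *Holomorphic disks and three-manifold invariants: properties and applications*, Ann. of Math. 159 (2004).
- [OS2] P. Ozsváth, Z. Szabó, *Heegaard Floer homology and contact structures*, Duke Math. J. 129 (2005).
- [OS3] P. Ozsváth, Z. Szabó, *Holomorphic triangles and invariants for smooth four-manifolds*, Adv. Math. 202 (2006).
- [OST] P. Ozsváth, Z. Szabó, D. Thurston, *Legendrian knots, transverse knots and combinatorial Floer homology*, Geom. Topol. 12 (2008).
- [P] O. Plamenevskaya, *Contact structures with distinct Heegaard Floer invariants*, Math. Res. Lett. 11 (2004).
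- [S] M. Sakuma, *The geometries of spherical Montesinos links*, Kobe J. Math. 7 (1990).
- [T] T. Tanaka, *Maximal Bennequin numbers and Kauffman polynomials of positive links*, Proc. Amer. Math. Soc. 127 (1999).
- [W] S. Wan, *Naturality of Legendrian LOSS invariant under positive contact surgery*, arXiv:2306.09516.
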